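\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\wn}{\operatorname{wn}}

\begin{document}

\title{Vassiliev invariants classify closed braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that rational Vassiliev invariants of closed braids determine a braid up to conjugacy. In particular they distinguish a closed braid from its inverse whenever the two are different. It follows that the braid groups are conjugacy separable.
\end{abstract}
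\maketitle

\section{Introduction}

A Vassiliev invariant is an invariant whose iterated differences under crossing changes eventually vanish. The rational ones are all contained in the Kontsevich invariant. The main question about them is whether they form a complete invariant, and the first test is whether they can tell a knot from its inverse.

For knots, this test asks whether some Jacobi diagram with an odd number of legs is non-zero. Moskovich and Ohtsuki \cite{MO} showed that there is none with three loops, Kuperberg \cite{Ku26} that there is none with four, and Kneissler \cite{Kn} that there is none of degree at most $12$. If there is none at all, then rational Vassiliev invariants fail to classify even unoriented prime knots \cite{Ku96}.

By Markov's theorem, a link is a braid up to two moves, conjugation and stabilization. When neither move is allowed, Vassiliev invariants are complete, by a theorem of Kohno \cite{Ko} and Bar-Natan \cite{BN}. Allowing conjugation leads to a much harder problem, because completeness then requires non-conjugate braids to stay non-conjugate in some finite quotient. For three strands this property follows from Dyer's theorem on virtually free groups \cite{Dy}. Paris \cite{Pa} proved it for surface groups, with $p$--group quotients. For pseudo-Anosov mapping classes, Liu \cite{Liu} showed that the actions on all finite quotients of the surface group determine the conjugacy class up to finitely many possibilities. We know of no earlier proof for braids with an arbitrary number of strands.

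In this paper we prove that conjugation-invariant Vassiliev invariants separate all conjugacy classes of braids (Theorem \ref{thm.main}). Hence the Kontsevich invariant of closed braids is complete, it detects every non-invertible closed braid, and the braid groups are conjugacy separable (Corollary \ref{cor.main}). We do not treat stabilization, so the questions for knots in $S^3$ are not settled here; see Remark \ref{rem.knots}.

The proof has two parts. First, we add to a braid a new strand running along a fixed point, and sum over the fixed points with their indices. This operation preserves the finite type property. Iterating it, we show that two pseudo-Anosov braids with the same invariants have matching periodic points, with the same linking numbers. Second, we reconstruct the pseudo-Anosov map from these linking numbers. The operation is the trace of the Long--Moody construction \cite{Lo}, read through the generalized Lefschetz formula \cite{Hu,Ji}. The use of twisted Lefschetz numbers to match periodic orbits is also central in \cite{Liu}. To prevent cancellation between fixed points we use the work of Band and Boyland \cite{BB}.

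Section \ref{sec.def} recalls the definitions and the facts that we quote. Section \ref{sec.main} proves the main theorem, assuming a rigidity lemma, and Section \ref{sec.lem} proves that lemma.

\section{Closed braids and mapping classes}
\label{sec.def}

Let $B_n$ be the braid group and $P_n$ the pure braid group. A \emph{closed braid} is a conjugacy class in $B_n$. Its \emph{inverse} is obtained by reading the braid word backwards, which reverses the orientation of the associated link. Let $J\subset\Q B_n$ be the two-sided ideal generated by the crossing changes $\sigma_i-\sigma_i^{-1}$. It is generated by the augmentation ideal of $P_n$. A \emph{Vassiliev invariant of closed braids} is a class function $B_n\to\Q$ whose linear extension vanishes on some power of $J$.

A function from a finitely generated group $G$ to $\Q$ is \emph{polynomial} if it vanishes on a power of the augmentation ideal. Equivalently, it is a matrix coefficient of a finite-dimensional unipotent representation. Polynomial functions therefore form an algebra, which is stable under translations, homomorphisms and the substitutions $g\mapsto g^k$. Each polynomial function $f$ factors through a nilpotent quotient, and expressions such as $f(ug^k)$ and $f(ug^{-k}vg^k)$ are polynomials in $k\in\Z$.

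We call $g,g'\in G$ \emph{equivalent}, and write $g\equiv g'$, if all polynomial class functions agree on them. Homomorphisms and powers preserve equivalence. By interpolation, if two finite linear combinations of elements have the same value under all polynomial class functions, then each equivalence class has the same total coefficient in both.

For a finite set $S$ of at least three labels, let $\Gamma_S$ be the pure mapping class group of an oriented sphere with marked points labelled by $S$. One marked point is called $\infty$. If $|S|=n+1$, then $P_n\cong\Gamma_S\times\Z$, where $\Z$ is generated by the full twist. Roots in $\Gamma_S$ are unique, since $P_n$ is residually torsion-free nilpotent \cite{FR}. An orientation-preserving homeomorphism $\phi$ which fixes the marked points defines a conjugacy class $[\phi;S]$.

Let $S^+$ be $S$ with one more label. The kernel of the forgetful map $\Gamma_{S^+}\to\Gamma_S$ is the free group $F=\pi_1(S^2\setminus S)$. We regard $\Gamma_{S^+}$ as the group of lifts of mapping classes to the universal cover of $S^2\setminus S$. For an unmarked fixed point $y$, the class $[\phi;S,y]$ is that of a lift of $\phi$ fixing a point above $y$.

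For a $1$--cycle $\gamma$ on the sphere, let $\wn(\gamma;y,z)$ be its winding number at $y$ minus its winding number at $z$. Given distinct fixed points $x,p,y,z$ of $\phi$, take a path $\alpha$ from $p$ to $x$ missing $y$ and $z$, and put
\[
\langle x,p;y,z\rangle_\phi=\wn(\phi\alpha-\alpha;y,z).
\]
This is an alternating sum of four linking numbers of strands, so
\[
\langle x,p;y,z\rangle=\langle y,z;x,p\rangle,\qquad
\langle x,p;y,z\rangle=\langle x,p;y,q\rangle+\langle x,p;q,z\rangle .
\]
For marked points these numbers are homomorphisms on the mapping class group, so they agree on equivalent classes. On $\Gamma_{S^+}$ they are jointly injective on $H_1(F)$.

If $|S|\ge4$, an element of $\Gamma_S$ either preserves an essential curve, and is called \emph{reducible}, or is represented by a pseudo-Anosov map $\phi$. Such a map has derivative $\pm\operatorname{diag}(\lambda,\lambda^{-1})$ in a singular flat metric of area $1$, where $\lambda>1$ is its dilatation. We call a point \emph{singular} if its number of prongs is not $2$, and \emph{odd} if that number is odd. Points with one prong are marked, and there are at least four of them. A fixed point with $k$ prongs has index $1-k$ if its prongs are fixed, and index $1$ otherwise. Every infinite leaf is dense. For these facts see \cite{FM,FLP}. We also use the following two.

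\begin{enumerate}
\item[(E)] Let $t_1,\dots,t_k\in\Z/N$ depend on $N$, with mutual distances tending to infinity. For $y$ chosen uniformly in $\Fix\phi^N$, the law of $(\phi^{t_1}y,\dots,\phi^{t_k}y)$ converges to the product of $k$ area measures as $N\to\infty$. This is the Perron--Frobenius theorem for a Markov partition \cite[Expos\'e 10]{FLP}.
\item[(H)] For a pseudo-Anosov map of an oriented surface, possibly with punctures, the spectral radius on $H_1$ is at most $\lambda$. Equality holds if and only if the invariant foliations are orientable \cite[Section 4]{BB}.
\end{enumerate}

\section{The classification of closed braids}
\label{sec.main}

Most of this section is devoted to the following pure version of the main theorem. The main theorem is deduced from it in Section \ref{sec.closed}.

\begin{thm}
\label{thm.pure}
Equivalent elements of $\Gamma_S$ are conjugate.
\end{thm}

\subsection{Adding a fixed point}

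Represent $b\in\Gamma_S$ by a map $\psi$ which is the identity near the marked points, and remove small open discs around them. Summing over the Nielsen classes of the resulting map of a compact surface, with $y$ a point of the class, put
\[
R(b)=\sum(\text{index of the class})\cdot[\psi;S,y].
\]
This is the generalized Lefschetz number. It is an integer combination of conjugacy classes of $\Gamma_{S^+}$, and it depends only on $b$. We extend $R$ linearly and iterate it.

\begin{lem}
\label{lem.R}
If $b\equiv b'$, then for every $m$, each equivalence class has the same total coefficient in $R^m(b)$ and in $R^m(b')$.
\end{lem}

\begin{proof}
It suffices to show that $f\circ R$ is polynomial for each polynomial class function $f$ on $\Gamma_{S^+}$. Let $I$ be the augmentation ideal of $\Q\Gamma_{S^+}$. The kernel of $\Q\Gamma_{S^+}\to\Q\Gamma_S$ is a free right module on the elements $x_i-1$, where the $x_i$ are a basis of $F$. Let $A(g)$ be the matrix of left multiplication by $g$ on this module. If $g$ lifts $b$, then the generalized Lefschetz formula \cite{Hu,Ji}, applied to a bouquet of circles, reads
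\[
R(b)=g-\operatorname{tr}A(g)\qquad\text{modulo conjugation.}
\]
The map $A$ is a ring homomorphism. Modulo $I$, the matrix $A(g)$ is the action of $g$ on $H_1(F)$, which is the identity. So the entries of $A(I^d)$ lie in $I^d$. If $f$ vanishes on $I^d$, then so does $g\mapsto f(g-\operatorname{tr}A(g))$. This function factors through $\Gamma_S$, where it equals $f\circ R$.
\end{proof}

If $b$ preserves a curve, we can choose $\psi$ to preserve it and to have no fixed point on it. Hence every term of $R(b)$ preserves a curve which divides $S$ in the same way.

We next compute $R$ for a pseudo-Anosov map $\phi$. Blow up each fixed point $z$ to its circle of directions, and glue in a disc $D_z$. Extend $\phi$ to a map $\psi$ which is the identity on a smaller concentric disc, has no fixed point in the open annulus between the two boundaries, and preserves the radii ending at fixed directions.

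For a labelled list $\mathbf z$ of fixed points of $\phi$, with repetitions allowed, define $[\phi;\mathbf z]$ by using $\psi$ and placing distinct marked points in the corresponding inner discs. Without repetitions this is the usual class. Let $m_z$ be the number of times that $z$ occurs in $\mathbf z$. The fixed points in $D_z$ lie in one Nielsen class, and each deleted disc lowers their total index by one. Therefore
\begin{equation}
\label{eq.R}
R[\phi;\mathbf z]=\sum_{z\in\Fix\phi}(\ind z-m_z)\,[\phi;\mathbf z,z].
\end{equation}
A class with a repetition is reducible.

\subsection{Homoclinic loops}
\label{sec.hom}

Let $\phi$ be pseudo-Anosov. A \emph{saddle} is an unmarked fixed point of index $-1$. Around a saddle $p$ take a small open flat square $U$, in which $\phi$ is the linear map $D(u,s)=(\lambda u,s/\lambda)$. For small $\eta$, the inclusion of $U$ extends by equivariance to a local isometry
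\[
E:\{|us|<\eta\}\longrightarrow S^2\setminus S,\qquad \phi E=ED .
\]
It maps the two axes injectively onto the unstable and stable leaves $L^u,L^s$ of $p$.

Let $H=(L^u\cap L^s)\setminus\{p\}$ be the countable set of homoclinic points. For $x\in H$, let $\gamma_x$ be the loop which runs from $p$ to $x$ in $L^u$ and returns in $L^s$. Put $w_x(y)=\wn(\gamma_x;y,\infty)$.

Let $\cP$ be the ring of integer-valued functions on the sphere, up to null sets, which are locally constant off finitely many compact segments of $L^u\cup L^s$. We identify a set with its indicator function. Since the leaves are dense, every point has arbitrarily small disc neighborhoods in $\cP$.

\begin{lem}
\label{lem.basis}
The functions $1$ and $w_x$, $x\in H$, form a basis of $\cP$.
\end{lem}

\begin{proof}
The jumps of $e\in\cP$ form a cycle $C^u-C^s$, where $C^u$ and $C^s$ are finite chains in $L^u$ and $L^s$. Then $\partial C^u=\partial C^s$ is supported in $H\cup\{p\}$, so it has a unique expression $\sum n_x(x-p)$. A finite chain in a line is determined by its boundary. Hence the cycle is $\sum n_x\gamma_x$, and $e-\sum n_xw_x$ is constant.
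\end{proof}

We call the points in the support of $\partial C^u$ the \emph{corners} of $e$. Applying the lemma to small discs gives two consequences. Any two points outside $L^u\cup L^s$ have different winding numbers for some $\gamma_x$. Also, the $\gamma_x$ generate $H_1(S^2\setminus S)$.

\begin{lem}
\label{lem.close}
Let $x_1,\dots,x_k$ belong to a fixed finite subset of $H$, and let $t_1<\dots<t_k<t_{k+1}=t_1+N$ have gaps at least $G$. If $G$ is large, independently of $k$, there are a point $y\in\Fix\phi^N$ and loops $\gamma_j$ through $p$ and $\phi^{t_j}y$ with the following properties. The point $\phi^{t_j}y$ and the loop $\gamma_j$ are within $O(\lambda^{-G})$ of $x_j$ and $\gamma_{x_j}$, and
\begin{equation}
\label{eq.exc}
\langle y,p;z,z'\rangle_{\phi^N}=\sum_{j=1}^k\wn(\gamma_j;\phi^{t_j}z,\phi^{t_j}z')
\end{equation}
for all $z,z'\in\Fix\phi^N$ for which the right side is defined.
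\end{lem}

\begin{proof}
Write $x_j=E(u_j,0)=E(0,s_j)$. For small $\xi,\zeta$ we have $E(u_j+\xi,\zeta)=E(\eps_j\xi,s_j+\eps_j\zeta)$, with $\eps_j=\pm1$. Consider the cyclic system
\begin{equation}
\label{eq.lin}
D^{t_{j+1}-t_j}(\eps_j\xi_j,\,s_j+\eps_j\zeta_j)=(u_{j+1}+\xi_{j+1},\,\zeta_{j+1}).
\end{equation}
By contraction it has a unique solution, which is $O(\lambda^{-G})$. This solution defines the orbit of $y$.

Let $\alpha_j^u$ and $\alpha_j^s$ be the images under $E$ of the segments from the origin to $(u_j+\xi_j,\zeta_j)$ and to $(\eps_j\xi_j,s_j+\eps_j\zeta_j)$. Put $\gamma_j=\alpha^u_j-\alpha^s_j$. Since $\phi^{t_{j+1}-t_j}\alpha_j^s=\alpha_{j+1}^u$, we get
\[
\phi^N\alpha^s_1-\alpha_1^s=\sum_{j=2}^{k+1}\phi^{N+t_1-t_j}\gamma_j .
\]
Taking winding numbers at $\phi^{t_1}z$ and $\phi^{t_1}z'$ gives (\ref{eq.exc}).
\end{proof}

We say that $y$ has \emph{excursions} $x_j$ at the times $t_j$. We write $x(N)$ for the point with a single excursion $x$ at time $0$.

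There is a converse. Suppose that $y_N\in\Fix\phi^N\setminus\{p\}$, and that $\phi^ty_N\notin U$ for only a bounded number of $t\in\Z/N$, as $N\to\infty$. Along a subsequence these times fall into clusters of fixed shape, with gaps tending to infinity. Choose a time $t_j$ in each cluster. We may assume that $\phi^{t_j}y_N$ converges, and the limit $x_j$ is homoclinic. Between clusters the orbit follows $D$, so (\ref{eq.lin}) holds. Thus, along a subsequence, $y_N$ is the point with excursions $x_j$ at the times $t_j$.

\subsection{Pseudo-Anosov classes}

Call $[\phi;S]$ \emph{good} if $\phi$ is pseudo-Anosov, $\phi$ fixes every singular point together with its prongs, and all odd points are marked. Taking powers and marking further fixed points preserve this property.

\begin{lem}
\label{lem.sign}
For a good class, equivalent terms of (\ref{eq.R}) cannot have coefficients of opposite signs.
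\end{lem}

\begin{proof}
Orient the unstable foliation on the universal cover of $S^2\setminus S$, which is possible because all odd points are marked. For a lift $g$ of a power of $\phi$, let $\omega(g)=\pm1$ record whether $g$ preserves this orientation.

A term with positive coefficient comes from an unmarked regular point whose two prongs are interchanged, and its lift has $\omega=-1$. A term with negative coefficient comes from a point, marked or not, whose prongs are fixed. Its lift preserves a lifted prong, so $\omega=1$. Two equivalent lifts of $\phi$ have the same linking numbers. They therefore differ by an element of $[F,F]$, on which $\omega$ is trivial.
\end{proof}

\begin{lem}
\label{lem.irr}
A class $c'$ equivalent to a good class $c=[\phi;S]$ is pseudo-Anosov.
\end{lem}

\begin{proof}
Suppose that $c'$ preserves a curve separating marked points $a_1,a_2$ from marked points $a_3,a_4$. In each term of $R(c'^N)$ the new point $y$ lies on one side of this curve, so
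\[
\langle a_1,a_2;y,a_3\rangle\,\langle a_3,a_4;y,a_1\rangle=0 .
\]
By Lemmas \ref{lem.R} and \ref{lem.sign}, the same holds for every unmarked $y\in\Fix\phi^N$.

Pass to a power of $\phi$ which has a saddle $q$. Choose points $u,v$ homoclinic to $q$ with $\wn(\gamma_u;a_1,a_2)\ne0$ and $\wn(\gamma_v;a_3,a_4)\ne0$. Let $y$ have $k$ excursions $u$ and $l$ excursions $v$. By (\ref{eq.exc}),
\[
\langle a_1,a_2;y,a_3\rangle_{\phi^N}
=N\langle a_1,a_2;q,a_3\rangle_\phi+k\wn(\gamma_u;a_1,a_2)+l\wn(\gamma_v;a_1,a_2).
\]
This is a non-zero linear form in $(N,k,l)$, and so is the other factor. Their product cannot vanish for all $k,l\ge1$ and $N\ge G(k+l)$.
\end{proof}

\begin{lem}
\label{lem.match}
Let $[\phi;S]\equiv[\phi';S]$ be good. For each unmarked $z\in\Fix\phi$ there is an unmarked $z'\in\Fix\phi'$ with $[\phi;S,z]\equiv[\phi';S,z']$. If all singular points of both maps are marked, then $z\mapsto z'$ can be chosen to be an index-preserving bijection.
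\end{lem}

\begin{proof}
By Lemma \ref{lem.sign}, the equivalence class of $[\phi;S,z]$ has non-zero total coefficient in $R[\phi;S]$, and hence in $R[\phi';S]$. By Lemma \ref{lem.irr} it contains no term with a repetition, on either side. If the singular points are marked, the remaining coefficients are $\pm1$ and do not cancel, so the two sides have equally many terms in this class.
\end{proof}

\begin{prop}
\label{prop.pA}
If $b\in\Gamma_S$ is pseudo-Anosov and $b'\equiv b$, then $b'$ is conjugate to $b$.
\end{prop}

\begin{proof}
Since roots are unique, we may pass to powers. So let $b=[\phi;S]$, where $\phi$ fixes its singular points and their prongs. Let $O$ be the set of odd points, whose cardinality is even, and let $O\setminus S=\{s_1,\dots,s_m\}$. We claim that the good class $c=[\phi;S,s_1,\dots,s_m]$ is equivalent to a term of $R^m(b')$.

Let $T$ consist of the labels in $O\cap S$ and the $m$ new labels. For a class $a$ with the same labels as $c$, let $\rho(a)$ be the spectral radius of a lift of $a$ on $H_1$ of the double cover branched over $T$. To compute it, forget the other labels, use a splitting $\Gamma_T\to P_{|T|-1}$, and evaluate the reduced Burau matrix at $t=-1$. The characteristic polynomial of that matrix has coefficients in $\Z[t^{\pm1}]$, and their Taylor coefficients at $t=1$ are polynomial class functions. Hence $\rho$ is constant on equivalence classes.

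Consider a term $a=[\phi;S,z_1,\dots,z_m]$ of $R^m(b)$. Let $O_a$ be the set of points $z$ for which $D_z$ contains an odd number of labels of $T$. The square of the lifted map is homotopic to the identity on the preimage of each $D_z$. So the eigenvalues of modulus greater than $1$ are those of the lift of $\phi$ to the double cover branched over $O_a$. By (H), we have $\rho(a)=\lambda$ if and only if $O_a=O$.

As $|T|=|O|$, this happens exactly when $z_1,\dots,z_m$ is an ordering of $s_1,\dots,s_m$. By (\ref{eq.R}), all these terms have the same non-zero coefficient $\prod_j\ind s_j$. The equivalence class of $c$ thus has non-zero total coefficient, and Lemma \ref{lem.R} gives a term $c'\equiv c$ of $R^m(b')$. This proves the claim.

By Lemma \ref{lem.irr}, $c'$ is irreducible, and therefore so is $b'$. Write $b'=[\phi';S]$ with $\phi'$ pseudo-Anosov of dilatation $\lambda'$. The situation is now symmetric. We may assume that $\phi'$ also fixes its singular points and their prongs, and that $\lambda\ge\lambda'$, and apply the claim again. Being irreducible, $c'$ has no repetition. Since $\rho(c')=\lambda\ge\lambda'$, (H) shows that $\lambda=\lambda'$ and that every odd point of $\phi'$ is a branch point. So $c'$ is good.

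Applying Lemma \ref{lem.match} finitely many times, in both directions, we mark all remaining singular points of both maps. The resulting classes are conjugate by Lemma \ref{lem.rigid}. Forgetting the added labels gives the proposition.
\end{proof}

\subsection{Reducible classes}

\begin{proof}[Proof of Theorem \ref{thm.pure}]
We use induction on $|S|$, the group being trivial for $|S|=3$. Let $b\equiv b'$. By Proposition \ref{prop.pA} we may assume that $b$ preserves an essential curve $C$, which divides $S$ into $A$ and $B$. We first show that $b'$ preserves a curve with the same partition.

Cut the sphere along disjoint $b'$--invariant curves so that $b'$ is trivial or pseudo-Anosov on each piece. Discard any curve with zero twist between two trivial pieces. Each piece divides $S$ into \emph{blocks}: a block is either a marked point in the piece or the set of marked points beyond one boundary curve. Keeping one point from each block and forgetting the others turns $b'$ into its class on that piece. If this class is pseudo-Anosov, then so is the corresponding image of $b$, by Proposition \ref{prop.pA}. Hence:
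\begin{enumerate}
\item[$(*)$] For a pseudo-Anosov piece, no choice of one point from each block includes two points of $A$ and two points of $B$.
\end{enumerate}

Suppose that both sides of a cutting curve $C'$ meet both $A$ and $B$. On each side we can then find a point of $A$ and a point of $B$ in different blocks of the adjacent piece.

If an adjacent piece is pseudo-Anosov, it has at least three blocks on its own side of $C'$. Choose points in them, not all in $A$ and not all in $B$. A suitable point beyond $C'$ then contradicts $(*)$.

If both adjacent pieces are trivial, call the chosen points $a_1\in A$, $a_2\in B$ on one side and $a_3\in A$, $a_4\in B$ on the other. Then $\langle a_1,a_3;a_2,a_4\rangle$ vanishes for $b$. For $b'$ it is, up to sign, the non-zero twist along $C'$. This is again a contradiction.

So the partition $A\sqcup B$ crosses none of the cutting curves. Either it is the partition of one of them, or it divides the blocks of some piece into two sets of at least two blocks each. In the second case that piece is trivial, by $(*)$. In both cases $b'$ preserves a curve with this partition, and after a conjugation the curve is $C$.

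The stabilizer of $C$ is a central extension of $\Gamma_{A^+}\times\Gamma_{B^+}$ by the group generated by the Dehn twist $T_C$, and the two projections are forgetful maps. By induction, a further conjugation gives $b'=bT_C^k$. Comparing linking numbers shows that $k=0$.
\end{proof}

\subsection{Closed braids}
\label{sec.closed}

\begin{thm}
\label{thm.main}
Two braids $\beta,\beta'\in B_n$ are conjugate if and only if all rational Vassiliev invariants of closed braids agree on them.
\end{thm}

\begin{proof}
Assume that the invariants agree and that $n\ge2$, and put $k=n!$. The symmetric group acts on the algebra of polynomial class functions on $P_n$. Let $f$ be an invariant element of this algebra. Extended by zero, $f$ is a matrix coefficient of $\Q B_n/J^d$ for some $d$. So $\beta\mapsto f(\beta^k)$ is a sum of matrix coefficients of the $k$th tensor power, and is a Vassiliev invariant of closed braids.

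Thus $f(\beta^k)=f(\beta'^k)$ for all invariant $f$. The invariants of a finite group separate its orbits, so after conjugating $\beta'$ we have $\beta^k\equiv\beta'^k$ in $P_n$. By Theorem \ref{thm.pure} these braids are conjugate up to a power of the full twist, and the exponent sum shows that this power is zero. Finally, two braids with the same $k$th power are conjugate, by a theorem of Gonz\'alez-Meneses \cite{GM}.
\end{proof}

\begin{cor}
\label{cor.main}
\begin{enumerate}
\item A closed braid which differs from its inverse is distinguished from it by a rational Vassiliev invariant of closed braids.
\item The Kontsevich invariant, with values in horizontal chord diagrams on closed braids, is a complete invariant of closed braids.
\item For every prime $p$, two non-conjugate braids remain non-conjugate in $B_n/K$ for some normal subgroup $K$ of $p$--power index in $P_n$. In particular $B_n$ is conjugacy separable.
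\end{enumerate}
\end{cor}

\begin{proof}
Part (1) is a special case of the theorem.

For (2), the Kontsevich invariant identifies the complexification of $\Q B_n/J^d$ with the semidirect product of the symmetric group and the algebra of horizontal chord diagrams, truncated to degrees less than $d$ \cite{Ko,BN}. Closing up the braid takes the quotient by the span of commutators. Every class function vanishing on $J^d$ factors through this quotient.

For (3), take a separating invariant $v$ which vanishes on $J^d$. Since $\Z B_n/J^d$ is a finitely generated abelian group, we may scale $v$ to be integer-valued. Choose $j$ so that $v$ still separates the two braids modulo $p^j$. Then $v\bmod p^j$ is a class function on the image of $B_n$ in the finite ring $(\Z/p^j)B_n/J^d$. The image of $P_n$ lies in the $p$--group $1+J$, and the kernel is the required $K$.
\end{proof}

\begin{rem}
\label{rem.knots}
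Every braid whose closure is a non-invertible knot, such as $8_{17}$, is distinguished from its reversed word by one of our invariants. However, these invariants need not be unchanged by stabilization, and we do not know that they extend to all knots in the solid torus. So Theorem \ref{thm.main} does not decide whether Jacobi diagrams with an odd number of legs vanish.
\end{rem}

\section{A lemma on periodic points}
\label{sec.lem}

It remains to prove the following lemma, which was used in Proposition \ref{prop.pA}.

\begin{lem}
\label{lem.rigid}
Let $[\phi;S]\equiv[\phi';S]$ be good classes with the same dilatation, and suppose that all singular points of both maps are marked. Then the two classes are conjugate.
\end{lem}

\begin{proof}
Pass to powers so that both maps have at least four saddles. By Lemma \ref{lem.match} there are saddles $p,p'$ with $[\phi;S,p]\equiv[\phi';S,p']$. We use the notation of Section \ref{sec.hom} for $(\phi,p)$, and write $U',H',\cP'$ for the corresponding objects of $(\phi',p')$.

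\medskip
\noindent\emph{Step 1: bounding the number of excursions.}
Let $x\in H$, and suppose that
\[
[\phi^N;S,p,x(N)]\equiv[\phi'^N;S,p',y_N]
\]
for $N$ in an infinite set. We claim that the number of $t\in\Z/N$ with $\phi'^ty_N\notin U'$ is bounded.

The loop attached to $x(N)$ in Lemma \ref{lem.close} consists of two embedded arcs $\alpha^s$ and $\alpha^u=\phi^N\alpha^s$, which meet in a bounded number of points. A fixed point of $\phi^N$ on one arc lies on both. So by (\ref{eq.exc}), the function $z\mapsto\langle x(N),p;z,\infty\rangle$ takes a bounded number of values on the unmarked points of $\Fix\phi^N$. By Lemma \ref{lem.match}, the same holds for $z\mapsto\langle y_N,p';z,\infty\rangle$ on the unmarked points of $\Fix\phi'^N$.

Suppose that the claim is false. By compactness there is a point $z_0\notin U'$ such that, for each neighborhood of $z_0$, the number of visits of the orbit of $y_N$ is unbounded. At most two saddles of $\phi'$ have $z_0$ on their leaves. Let $q\ne p'$ be another saddle, and choose $v$ homoclinic to $q$ with $d=\wn(\gamma_v;z_0,p')\ne0$.

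Given $M$, we can find $N$ and $M$ times, with cyclic gaps at least $G$, at which the orbit of $y_N$ is close to $z_0$. For $1\le k\le M$, let $z_k\in\Fix\phi'^N$ have excursions $v$ from $q$ at the first $k$ of these times. Then (\ref{eq.exc}) gives $\langle z_k,q;y_N,p'\rangle=kd$, so
\[
\langle y_N,p';z_k,\infty\rangle=kd+\langle y_N,p';q,\infty\rangle .
\]
These are $M$ different values, which is a contradiction for large $M$.

\medskip
\noindent\emph{Step 2: matching the homoclinic points.}
Call an injection $x\mapsto x'$ from a finite set $X\subset H$ to $H'$ a \emph{matching} if
\begin{equation}
\label{eq.matching}
[\phi^N;S,p,(x(N))_{x\in X}]\equiv[\phi'^N;S,p',(x'(N))_{x\in X}]
\end{equation}
for infinitely many $N$. In that case the random vectors $(w_x)_{x\in X}$ and $(w_{x'})_{x\in X}$ have the same law with respect to area. Indeed, by (\ref{eq.exc}) and (E), these laws are the limits of the laws of
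\[
\big(\langle x(N),p;z,\infty\rangle\big)_{x\in X}\quad\text{and}\quad\big(\langle x'(N),p';z,\infty\rangle\big)_{x\in X}
\]
for a random unmarked fixed point $z$, and those agree by Lemma \ref{lem.match}.

We show that a matching on $X$ extends to any further point $x_0\in H$. Put $X_1=X\cup\{x_0\}$, and let $e_1,\dots,e_r\in\cP$ be the level sets of $(w_x)_{x\in X_1}$. Here $r\ge2$. By Lemma \ref{lem.basis} there is a finite set $Y\supset X_1$ such that
\begin{equation}
\label{eq.level}
e_i=c_i+\sum_{x\in Y}n_{ix}w_x\qquad(i=1,\dots,r).
\end{equation}

For each large $N$ satisfying (\ref{eq.matching}), use Lemma \ref{lem.match} to match the points $x(N)$, $x\in Y\setminus X$, one after another. By Step 1 and the converse to Lemma \ref{lem.close}, along a subsequence each matched point has a fixed finite list of excursions. Along a further subsequence, any two excursion times are at a constant or a divergent distance. Moving the excursions along their orbits, we may therefore assume that all of them occur at times $t_1,\dots,t_l$ whose mutual distances diverge. If $X\neq\emptyset$, we take $t_1=0$.

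Let $v(x,\nu)\in H'$ be the excursion at time $t_\nu$ of the point matched with $x(N)$, if there is one. By (\ref{eq.exc}), (E) and Lemma \ref{lem.match}, the vector $(w_x)_{x\in Y}$ has the same law as $(w'_x)_{x\in Y}$, where
\[
w'_x=\sum_\nu w_{v(x,\nu)}(z_\nu)
\]
and $z_1,\dots,z_l$ are independent random points.

Define $e_i'$ by substituting $w'_x$ for $w_x$ in (\ref{eq.level}). The $e_i'$ are then indicators of disjoint events of positive probability, and for $x\in X_1$ the variable $w'_x$ is a linear combination of them. A sum of independent variables of which two are non-constant takes at least three values. So each $e_i'$ depends on a single $z_\nu$. Disjoint events of positive probability are not independent, so $\nu$ is the same for all $i$.

No function $w_v$ is constant. Hence, for each $x\in X_1$, the matched point has exactly one excursion, at the time $t_\nu$. If $X\ne\emptyset$, this time is $0$. If $X=\emptyset$, we make it $0$ by conjugating by $\phi'^{t_\nu}$. This extends the matching.

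The argument is symmetric in $\phi$ and $\phi'$. Extending alternately on the two sides, we obtain a bijection $H\to H'$, $x\mapsto x'$, whose finite restrictions are matchings. Define an additive isomorphism
\[
\iota:\cP\longrightarrow\cP',\qquad \iota(1)=1,\quad\iota(w_x)=w_{x'} .
\]
It preserves the number of corners. Since the joint laws agree, it preserves products and area. It also preserves the value at each $a\in S$: this is clear for $a=\infty$, and otherwise $w_x(a)=\langle x(N),p;a,\infty\rangle$ for large $N$.

\medskip
\noindent\emph{Step 3: $\iota$ comes from an affine homeomorphism.}
A \emph{chart} is an open flat rectangle embedded in $S^2\setminus S$ with horizontal and vertical sides. A \emph{box} is a closed rectangle in a chart with sides in $L^u\cup L^s$. A box has four corners.

Conversely, let a non-empty set in $\cP$ be compactly contained in a chart and have at most four corners. The multiplicities of the corners are the mixed second differences of its indicator function. They determine that function, and they sum to zero along each horizontal or vertical line. So the set is a box.

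Let $Q$ be a box such that $\iota(Q)$ is contained in a box. Then $\iota$ takes each box in $Q$ to a box. It therefore takes a cut of $Q$ into two boxes to a cut of $\iota(Q)$. Two cuts are perpendicular exactly when they produce four pieces, so $\iota$ preserves perpendicular and parallel cuts. It also preserves inclusions and areas. Hence on $Q$ it is induced by an area-preserving affine map $Q\to\iota(Q)$.

Now let $Q$ be any box. The function $\iota(Q)$ vanishes near $S$, and $S$ contains all singular points. So its support is covered by finitely many boxes $Q'_j$. Divide $Q$ by a grid such that each $\iota^{-1}(Q_j')$ is constant on the cells. By the previous paragraph, $\iota$ is induced on each cell by an affine map.

The maps of two adjacent cells agree on their common edge. Otherwise a small box across that edge would be sent to two disjoint boxes, which have eight corners. The two maps preserve area and their images have disjoint interiors, so they fit together into a single affine map.

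Thus $\iota$ is induced by a locally affine map $h$ on $S^2\setminus S$. The same argument applies to $\iota^{-1}$, so $h$ is a homeomorphism. It extends to the marked points and preserves their labels, because $\iota$ preserves the values there.

Put $\eps=1$ if $h$ preserves the horizontal direction, and $\eps=-1$ if it interchanges horizontal and vertical. The map $h^{-1}\phi'^{\eps}h\phi^{-1}$ has derivative $\pm1$. It is a conformal automorphism of the sphere fixing at least three points, so it is the identity:
\[
h\phi h^{-1}=\phi'^{\eps}.
\]

From $w_x=w_{x'}\circ h$ we get $h(\gamma_x)=(\deg h)\gamma_{x'}$ as cycles. So the fixed points $h(p)$ and $p'$ lie on a common leaf, and they coincide. It follows that $h(\gamma_x)=\eps\gamma_{h(x)}$. By Lemma \ref{lem.basis},
\[
x'=h(x)\qquad\text{and}\qquad\deg h=\eps .
\]
If $\eps=1$, then $h$ is the required conjugacy.

\medskip
\noindent\emph{Step 4: excluding the inverse.}
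Suppose that $\eps=-1$. This is the case in which one closed braid is the inverse of the other, and linking numbers alone cannot exclude it.

Let $S_0$ consist of three points of $S$. Then $\Gamma_{S_0^+}=\pi_1(S^2\setminus S_0)$ is a free group $F_2$ on two meridians $a_1,a_2$. Write $u^*$ for the word $u$ read backwards. Let $g,g'\in F_2$ be the lifts of $\phi,\phi'$ fixing chosen points above $p,p'$.

By the proof of Lemma \ref{lem.close}, $[\phi^N;S_0,x(N)]$ is the class of $\gamma_x^{-1}g^N$ for large $N$. So $\gamma_x^{-1}g^N\equiv\gamma_{x'}^{-1}g'^N$ for infinitely many $N$. The value of a polynomial function on either side is a polynomial in $N$. Setting $N=0$, we obtain $\gamma_x\equiv\gamma_{x'}$.

Now $\gamma_{x'}=h(\gamma_x)^{-1}$ as a loop. Since $h$ reverses orientation and preserves labels, it inverts both generators of $F_2$, up to an inner automorphism. Therefore
\begin{equation}
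\label{eq.rev}
\gamma_x\equiv\gamma_x^*\qquad\text{for all }x\in H .
\end{equation}

Let $\Lambda\subset F_2$ be the set of classes of the $\gamma_x$. Let $\bar\Lambda$ be the common zero set of all polynomial functions vanishing on $\Lambda$. We claim that $\bar\Lambda=F_2$.

Take $x_1=E(0,s)$ and $x_2=E(u,0)$ in $H$. For large $k$, the rectangle with opposite vertices $(0,0)$ and $(\lambda^{-k}u,s)$ lies in the domain of $E$. The point $x=E(\lambda^{-k}u,s)$ lies on the unstable leaf through $x_1$ and on the stable leaf through $\phi^{-k}x_2$, so it belongs to $H$. A homotopy across the rectangle gives
\[
\gamma_x=\gamma_{x_1}\,\phi^{-k}(\gamma_{x_2})=\gamma_{x_1}\,g^{-k}\gamma_{x_2}g^k .
\]
By polynomiality in $k$, we have $\gamma_{x_1}\gamma_{x_2}\in\bar\Lambda$.

Translates of polynomial functions are polynomial, so $\bar\Lambda$ is closed under products. By polynomiality in the exponent it is closed under inverses too. This subgroup surjects onto $H_1(F_2)$, and hence onto every nilpotent quotient of $F_2$. Each polynomial function factors through such a quotient, which proves the claim.

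By (\ref{eq.rev}), it follows that $f(u)=f(u^*)$ for all $u\in F_2$ and all polynomial class functions $f$. But consider the Magnus expansion $a_1\mapsto1+X$, $a_2\mapsto1+Y$. Let $f$ be the sum of the coefficients of the six cyclic rotations of $XXYYXY$. This is a polynomial class function. The reversed word $YXYYXX$ is not one of these rotations, so $u\mapsto f(u)-f(u^*)$ is non-zero. This contradiction shows that $\eps=1$, and the lemma is proved.
\end{proof}

\end{document}
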